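\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\mc}{\mathsf{mincut}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xset}{\mathcal{X}}
\newcommand{\vset}{\mathcal{V}}

\begin{document}

\begin{titlepage}
\title{Approximate Cut-Preserving Vertex Sparsifiers\\ Require Exponential Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
We study how far a capacitated undirected graph with $k$ terminals can be compressed. A \emph{quality-$q$ cut sparsifier} is any graph on a superset of the terminals that reproduces, up to a factor $q$, the min-cut value of every bipartition of the terminals. Planar graphs and quasi-bipartite graphs have quality-$(1+\eps)$ cut sparsifiers of size near-linear in $k$. For general graphs, the best known size at this quality is $2^{2^k}$, which already suffices for exact preservation.

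We show that general graphs have no small approximate cut sparsifiers. There is a constant $\eps_0>0$ such that, whenever $2/\sqrt k\le\eps\le\eps_0$, some $k$-terminal graph requires
\[2^{(\eps^2k)^{\Omega(1/\eps^2)}}\]
vertices in every quality-$(1+\eps)$ cut sparsifier, regardless of how it is constructed. For fixed $\eps$ the bound is $2^{k^{\Omega(1/\eps^2)}}$. For $\eps=2/\sqrt k$ it is $2^{2^{\Omega(k)}}$, which is optimal up to the constant in the top exponent.

We also show that contraction-based cut sparsifiers need $2^{k^{\Omega(1)}}$ vertices for every constant quality, however large.
\end{abstract}
\end{titlepage}

\tableofcontents
\newpage

\section{Introduction}

Let $G$ be an undirected graph with edge capacities and a set $T$ of $k$ \emph{terminals}. A \emph{cut sparsifier} of $G$ is a graph $H$ containing $T$ in which every bipartition of $T$ has approximately the same min-cut value as in $G$. The approximation factor is the \emph{quality} of $H$, and $|V(H)|$ is its \emph{size}. The non-terminal vertices of $H$ are called \emph{Steiner vertices}. The goal is a good quality together with a size that depends only on $k$.

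Without Steiner vertices, quality $O(\log k/\log\log k)$ is achievable \cite{Moi09,LM10}, and constant quality is not \cite{CLLM10,MM10}. At the other extreme, Hagerup, Katajainen, Nishimura and Ragde \cite{HKNR98} obtained quality $1$ with $2^{2^k}$ vertices. Exact sparsifiers need $2^{\Omega(k)}$ vertices \cite{KR13,KR14}, and $2^{2^{\Omega(k)}}$ vertices if they must be obtained by contraction \cite{KPZ19}. These lower bounds rely on tiny differences between cut values, and do not apply once a small relative error is allowed.

For the two best understood graph families, such an error changes the answer completely. Quasi-bipartite graphs need exponential size at quality $1$, but Andoni, Gupta and Krauthgamer \cite{AGK14} achieved quality $1+\eps$ with size $\poly(k/\eps)$, later improved to $\tilde O(k/\eps^2)$ \cite{JLLS23}. Planar graphs also need exponential size at quality $1$ \cite{KPZ19}, but Chen and Tan \cite{CT25} achieved quality $1+\eps$ with size $k\cdot\poly(\log k/\eps)$. For general capacitated graphs, nothing substantially better than the exact construction is known. This leaves the following question.
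\[\emph{Does every graph have a small cut sparsifier of quality $1+\eps$?}\]

Chen and Tan \cite{CT25} also proved that contraction needs $k^{\tilde\Omega(1/\eps)}$ vertices to reach quality $1+\eps$. Their hard instance is quasi-bipartite, so sampling compresses it to near-linear size. This illustrates the main obstacle to a negative answer: a sparsifier need not resemble the input graph in any way.

\subsection{Our Results}

Our main result answers the question negatively. It places no restriction on the sparsifier.

\begin{theorem}\label{thm: main}
There are constants $c,\eps_0>0$ such that, for every integer $k$ and every $\eps$ with $2/\sqrt k\le \eps\le\eps_0$, there is an undirected capacitated graph with $k$ terminals, all of whose quality-$(1+\eps)$ cut sparsifiers have at least $2^{(\eps^2k)^{c/\eps^2}}$ vertices.
\end{theorem}

For fixed $\eps\le\eps_0$, the bound is $2^{k^{\Omega(1/\eps^2)}}$. In particular, for every $C$ there is a constant $\eps>0$ for which even $2^{k^C}$ vertices do not suffice. An approximate sparsifier may thus have to be far larger than the table of all $2^k$ cut values.

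For $\eps=2/\sqrt k$, and hence for every smaller $\eps$, the bound is $2^{2^{\Omega(k)}}$. In this range the exact construction of \cite{HKNR98} is optimal, up to the constant in the top exponent.

The constant $\eps_0$ in our proof is small. For larger quality, we prove an exponential bound for sparsifiers obtained by contraction.

\begin{theorem}\label{thm: contraction}
There is a constant $c>0$ such that, for all $q\ge2$ and all integers $k\ge(24q)^4$, there is an undirected capacitated graph with $k$ terminals, all of whose quality-$q$ contraction-based cut sparsifiers have at least $\exp\big(c\,q^{-2}\,k^{c/(q^2\log q)}\big)$ vertices.
\end{theorem}

In particular, contraction to $\poly(k)$ vertices can lose a factor $\Omega(\sqrt{\log k}/\log\log k)$. Table~\ref{table} compares our bounds with earlier ones. We leave open whether unrestricted sparsifiers of a large constant quality can be small, and whether Theorem~\ref{thm: main} is tight for fixed $\eps$.

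{\renewcommand{\arraystretch}{1.5}
\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Graphs & Quality & Sparsifier & Size & Reference\\ \hline
Quasi-bipartite & $1+\eps$ & arbitrary & $\tilde O(k/\eps^2)$ & \cite{JLLS23}\\ \hline
Quasi-bipartite & $1+\eps$ & contraction & $k^{\tilde\Omega(1/\eps)}$ & \cite{CT25}\\ \hline
Planar & $1+\eps$ & arbitrary & $O(k\cdot\poly(\log k/\eps))$ & \cite{CT25}\\ \hline
General & $1$ & contraction & $\le 2^{2^k}$ & \cite{HKNR98}\\ \hline
General & $1$ & arbitrary & $2^{\Omega(k)}$ & \cite{KR13,KR14}\\ \hline
General & $1+2/\sqrt k$ & arbitrary & $2^{2^{\Omega(k)}}$ & Theorem~\ref{thm: main}\\ \hline
General & $1+\eps$, fixed $\eps\le\eps_0$ & arbitrary & $2^{k^{\Omega(1/\eps^2)}}$ & Theorem~\ref{thm: main}\\ \hline
General & any constant & contraction & $2^{k^{\Omega(1)}}$ & Theorem~\ref{thm: contraction}\\ \hline
\end{tabular}
\caption{Upper and lower bounds on the size of cut sparsifiers.}
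\label{table}
\end{table}}

\subsection{Technical Overview}

Counting cut functions cannot prove Theorem~\ref{thm: main}, since the bound exceeds the number of bits needed to write down all cut values approximately. Instead, we make the sparsifier play a game that can only be won with a huge number of states.

\paragraph{A game with many states.}
The states are the vertices of a constant-degree expander on $4^m$ vertices. The game has three phases. A few bits of an encoding of the state are read, then the state either stays or moves along a prescribed expander edge, and finally one more bit is read. Each phase has only $\poly(m)$ possible questions.

A dishonest player may use any hidden states, but their distribution between phases must not depend on the questions. A PCP of proximity forces most hidden states to decode to true states. The decoded distribution is then almost invariant under the expander moves, so its support is huge. The error-correcting code is essential, as it turns agreement on most bits into equality of states.

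\paragraph{Switches with constant overhead.}
To play the game in a graph, we need edges that the terminal partition turns on and off, in an arbitrary pattern, over $n$ designated partitions. The cut value spent on controlling an edge must be a small fraction of $1/\eps$ times its capacity. A binary multiplexer has depth $\log n$, which is too expensive.

We achieve overhead $O(1/\rho)$ for $n=(\rho^2k)^{\Omega(1/\rho^2)}$ partitions. The partitions are halfspaces in Gaussian space with nearly orthogonal normals, and the Steiner vertices form an $n$-dimensional hypercube. Partition $i$ has a cheap cut of its own, along coordinate $i$. Near-orthogonality prevents the other coordinates from imitating it. We can therefore place these $n$ cuts independently, each on either side of a distinguished vertex.

\paragraph{From a sparsifier to a player.}
In our graph, the three phases are separated by two cuts of capacity $1$. Any sparsifier has corresponding cuts of capacity at most $1+\eps$, and their edges will be the hidden states. For any three questions, one unit of flow can be sent through all phases while the switches are being controlled. This flow nearly saturates both cuts, which makes the distribution of the hidden state independent of the questions. Flow paths for different questions can then be spliced at the two cuts, and other min-cut values certify that the spliced paths give consistent answers.

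\subsection{Related Work}

\paragraph{Other work on cut and flow sparsifiers.}
In unweighted graphs whose terminals have total degree $C$, size $O(C^3)$ suffices for constant quality \cite{Chu12} and even for quality $1$ \cite{KW12}. These bounds are not functions of $k$ alone. Flow sparsifiers preserve multicommodity flows and are in particular cut sparsifiers, so our lower bounds apply to them. Their size is unbounded in $k$ at quality $1$ \cite{KM23}, and also at a quality slightly above $1$ if they are contraction-based \cite{CT24}. Chen, Tan and Yang \cite{CTY26} showed that contraction-based flow sparsifiers with $k\cdot2^{(\log k)^{\Omega(1)}}$ vertices can require quality $\Omega((\log k)^{0.3})$. Their size bound is $k^{1+o(1)}$, whereas Theorem~\ref{thm: contraction} gives a superpolynomial bound at the same quality.

\paragraph{Sources of the techniques.}
The closest earlier lower bound is that of Chen and Tan \cite{CT25}, which also places Steiner vertices in a hypercube with one coordinate per terminal cut. Our integration by parts is a version of the averaging argument used against Lipschitz extensions \cite{JL84}, which were connected to sparsifiers in \cite{MM10}. A linear relative of Theorem~\ref{thm: contraction} is the lower bound on the uniform approximation function of $L_1$ \cite{FJS88}. Nearly orthogonal directions give edge sets private to each direction in the Ruzsa--Szemer\'edi graphs of \cite{FLN02}. Forcing a large state space by a constant-error test based on codes is familiar from quantum self-testing \cite{NV18}. Programs whose state distribution does not depend on the input appear as catalytic branching programs \cite{Pot17}.

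\subsection{Organization}
Section~\ref{sec: prelim} gives definitions and states the two external results that we use. We prove Theorem~\ref{thm: main} in Section~\ref{sec: main} and Theorem~\ref{thm: contraction} in Section~\ref{sec: contraction}. One sampling lemma is proved in Appendix~\ref{apd}.

\section{Preliminaries}\label{sec: prelim}

Graphs are finite and undirected, with nonnegative real capacities $c(e)$. We write $\gamma$ and $\Phi$ for the standard normal density and distribution function.

\paragraph{Cuts and sparsifiers.}
For $S\subseteq T$, let $\mc_G(S)$ be the least capacity of a cut $(Y,V(G)\setminus Y)$ with $Y\cap T=S$. A graph $H$ with $T\subseteq V(H)$ is a \emph{quality-$q$ cut sparsifier} of $G$ if
\[\mc_G(S)\le\mc_H(S)\le q\cdot\mc_G(S)\qquad\text{for all }S\subseteq T.\]
Other normalizations differ only by a scaling of $H$. We call $H$ \emph{contraction-based} if it arises from a partition of $V(G)$, with at most one terminal per part, by merging each part into a single vertex.

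\paragraph{Flows.}
All flows are single-commodity. A \emph{demand} is a vector $D\in\R^T$ with sum zero. It is \emph{feasible} if some flow within the capacities has net outflow $D(t)$ at each terminal $t$, and zero elsewhere. By the max-flow min-cut theorem, this happens iff $\sum_{t\in S}D(t)\le\mc(S)$ for all $S\subseteq T$. We obtain the following.

\begin{observation}\label{obs: feasible}
Every demand that is feasible in $G$ is feasible in every cut sparsifier of $G$.
\end{observation}

\paragraph{Expanders and PCPs of proximity.}
For an integer $m\ge2$, let $\Omega=(\mathbb Z/2^m\mathbb Z)^2$. Let $\pi_0$ be the identity on $\Omega$, and let $\pi_1,\dots,\pi_4$ be the permutations sending $(x,y)$ to $(x+1,y)$, $(x,y+1)$, $(x+y,y)$ and $(x,x+y)$.

\begin{theorem}[\cite{Mar73,GG81}; see also \cite{Lee13}]\label{thm: expander}
There is a constant $h>0$, independent of $m$, such that $\sum_{j=1}^4|A\setminus\pi_j(A)|\ge h|A|$ for every $A\subseteq\Omega$ with $|A|\le|\Omega|/2$.
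\end{theorem}

\begin{theorem}[\cite{BGHSV06,DR06}]\label{thm: pcpp}
There is a constant $Q$ with the following property. For every Boolean circuit of size $s$ on a set $\xset$ of at most $s$ input variables, there are a set $\vset\supseteq\xset$ of $\poly(s)$ Boolean variables and a list of $\poly(s)$ constraints, each on at most $Q$ variables, such that:
\begin{itemize}
\item every accepted input extends to an assignment of $\vset$ that satisfies all constraints; and
\item every assignment of $\vset$ that violates fewer than half of the constraints agrees with some accepted input on all but at most $|\xset|/200$ variables of $\xset$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{thm: main}}\label{sec: main}

We first build the switches, and then define and analyze the game. We then assemble the hard instance and show that each of its sparsifiers yields a strategy for the game.

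\subsection{Preparation: hypercubes over Gaussian space}\label{sec: cube}

Let $U$ be a set of $K$ terminals, and let $a$ be a standard Gaussian vector in $\R^d$. Fix $0<\eta,\rho<1$, and set
\[\theta=\rho/\sqrt{1-\rho^2},\qquad \Lambda(x)=2\Phi(\theta x)-1.\]
The next lemma assigns to each terminal a probability density on Gaussian space. It is proved by random sampling in Appendix~\ref{apd}.

\begin{lemma}\label{lem: sampling}
There are an integer $n\ge\frac14e^{\eta^2d/4}$, unit vectors $g_1,\dots,g_n\in\R^d$, sets $S_1,\dots,S_n\subseteq U$, and functions $r_t:\R^d\to[0,\infty)$ with $\E[r_t(a)]=1$ for $t\in U$, such that $|\langle g_i,g_j\rangle|\le\eta$ for all $i\ne j$, and for all $i$,
\[
\E\big|f_i(a)-\Lambda(\langle a,g_i\rangle)\big|\le2\sqrt{\frac{(1-\rho^2)^{-d}}K},
\qquad\text{where}\quad f_i=\frac1K\Big(\sum_{t\in S_i}r_t-\sum_{t\notin S_i}r_t\Big).
\]
\end{lemma}

Write $X_j=\langle a,g_j\rangle$. Let $\psi_1,\dots,\psi_n:\R\to[-1,1]$ be nondecreasing, Lipschitz and piecewise smooth, and let $\zeta>0$. Given $a$, draw $b\in\set{\pm1}^n$ with independent coordinates, where $b_j$ has mean $\psi_j(X_j)$. The \emph{cube graph} has vertex set $U\cup\set{\pm1}^n$ and the following edges:
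\begin{itemize}
\item for $t\in U$ and $x\in\set{\pm1}^n$, an edge $(t,x)$ of capacity $\frac1K\E\big[r_t(a)\cdot\one[b=x]\big]$;
\item for $x,x'$ that differ only in coordinate $j$, an edge of capacity $\zeta\cdot\E\big[\psi_j'(X_j)\cdot\one[b\in\set{x,x'}]\big]$.
\end{itemize}

A cut separating $S_i$ from $U\setminus S_i$ is a function $\varphi:\set{\pm1}^n\to\set{\pm1}$, where $+1$ denotes the side of $S_i$. Let $b^{\oplus j}$ be $b$ with coordinate $j$ flipped, and define
\begin{gather*}
\bar\varphi(a)=\E[\varphi(b)\mid a],\qquad
\Delta_j(a)=\tfrac12\,\E\big[b_j(\varphi(b)-\varphi(b^{\oplus j}))\mid a\big],\\
I(\varphi)=\sum_{j}\E\big[\psi'_j(X_j)\cdot\one[\varphi(b)\ne\varphi(b^{\oplus j})]\big].
\end{gather*}
Let $\partial_i$ denote the derivative with respect to $a$ in direction $g_i$.

\begin{claim}\label{clm: cube}
The cut $\varphi$ has capacity $\frac12\big(1-\E[f_i\bar\varphi]\big)+\zeta I(\varphi)$. Moreover, for every measurable $\tau:\R\to[0,\tau_0]$,
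\[\E\big[\tau(X_i)\,|\partial_i\bar\varphi|\big]\le\E\big[\tau(X_i)\,\psi_i'(X_i)\,|\Delta_i|\big]+\tau_0\,\eta\,I(\varphi).\]
\end{claim}
\begin{proof}
The edges at $U$ have total capacity $1$. The indicator that $(t,x)$ is cut equals $(1-\varphi(x))/2$ for $t\in S_i$, and $(1+\varphi(x))/2$ otherwise. Summing gives the first term of the capacity. The hypercube edges give the second.

The function $\bar\varphi$ is the multilinear extension of $\varphi$, evaluated at $(\psi_j(X_j))_j$, and the $j$-th partial derivative of this extension is $\Delta_j$. Hence $\bar\varphi$ is Lipschitz, and almost everywhere
\[\partial_i\bar\varphi=\sum_j\langle g_i,g_j\rangle\,\psi_j'(X_j)\,\Delta_j.\]
For $j\ne i$, use $|\langle g_i,g_j\rangle|\le\eta$ and $|\Delta_j|\le\Pr[\varphi(b)\ne\varphi(b^{\oplus j})\mid a]$.
\end{proof}

\subsection{Constructing pins and switches}\label{sec: switch}

In this subsection assume that $\rho\le10^{-6}$ and $\rho^2K\ge10^{12}$. We apply Lemma~\ref{lem: sampling} with
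\[\eta=\frac1{100},\qquad d=\Big\lfloor\frac{\ln(10^{-6}\rho^2K)}{2\rho^2}\Big\rfloor\ge\frac{\ln(\rho^2K)}{8\rho^2}.\]
The resulting number of sets satisfies
\begin{equation}\label{eq: n}
n\ge(\rho^2K)^{10^{-6}/\rho^2}.
\end{equation}
Let $\lambda=2\gamma(0)\theta\ge\rho/2$. Since $(1-\rho^2)^{-d}\le e^{2\rho^2d}\le10^{-6}\rho^2K$, the error in Lemma~\ref{lem: sampling} is at most $4\lambda/1000$. Also, $|\Lambda(x)-\lambda x|\le\lambda\theta^2|x|^3/6$ and $\E|X_i|^3<2$. Together these give
\begin{equation}\label{eq: linear}
\E|f_i-\lambda X_i|\le\lambda/200\qquad\text{for all }i.
\end{equation}

We now construct a vertex whose side in each of the $n$ cuts can be prescribed arbitrarily.

\begin{lemma}\label{lem: pin}
For every $z\in\set{\pm1}^n$ there is a graph, called a \emph{pin}, that contains $U$ and a vertex $o$, called its \emph{port}, with the following property for every $i$. Among the cuts with $S_i$ on side $+1$ and $U\setminus S_i$ on side $-1$, the minimum has capacity at most $200/\rho$, and every cut with $o$ on side $-z_i$ exceeds the minimum by at least $1$.
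\end{lemma}
\begin{proof}
Take the cube graph with $\psi_j(x)=\max\set{-1,\min\set{1,x+z_j}}$ and $\zeta=\lambda\eta/2$. Join a new vertex $o$ to each $x\in\set{\pm1}^n$ by an edge of capacity $\lambda\Pr[b=x]$.

Fix $i$, and let $\val(\varphi,s)$ be the capacity of the cut $\varphi$ with $o$ on side $s$. The edges at $o$ contribute $\lambda(1-s\E[\bar\varphi])/2$. By Claim~\ref{clm: cube} and \eqref{eq: linear},
\begin{equation}\label{eq: pin}
\Big|\,2\,\val(\varphi,s)-\Big(1+\lambda-\lambda\,\E[(X_i+s)\bar\varphi]+\lambda\eta\,I(\varphi)\Big)\Big|\le\frac\lambda{200}.
\end{equation}

\paragraph{Case 1: $s=z_i$.}
Take $\varphi(b)=b_i$, so that $\bar\varphi=\psi_i(X_i)$ and $I(\varphi)\le1$. Let $Z=X_i+s$. We have $\E|Z|=1+2(\gamma(1)-\Phi(-1))>1.166$, and the density of $Z$ is below $0.4$. Thus
\[\E[(X_i+s)\bar\varphi]=\E\big[|Z|\min\set{|Z|,1}\big]\ge\E|Z|-0.4\int_{-1}^1|x|(1-|x|)\,dx>1.03.\]
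By \eqref{eq: pin}, $2\,\val(\varphi,s)\le1-0.015\lambda$.

\paragraph{Case 2: $s=-z_i$.}
Now $\varphi$ is arbitrary. The function $\gamma-\Phi$ tends to $0$ at $-\infty$, has derivative $-(x+1)\gamma(x)$, and is negative at $0$. So it is positive exactly on $(-\infty,x_0)$, for some $x_0\in(-1,0)$. Its positive part $P$ therefore satisfies
\[0\le P\le\gamma,\qquad P(x)=0\ \text{ for }x\ge0,\qquad -(x+1)\gamma(x)\le P'(x)\ \text{ for }x\ne x_0.\]
Let $\tau=P/\gamma$, $X=sX_i$ and $u=1-s\bar\varphi\ge0$. Integrating by parts along each line in direction $sg_i$,
\[
\E[(X_i+s)\bar\varphi]-1=\E[-(X+1)\,u]\le\E\Big[\frac{P'(X)}{\gamma(X)}\,u\Big]\le\E\big[\tau(X)\,|\partial_i\bar\varphi|\big].
\]
Since $z_i=-s$, the derivative $\psi_i'(X_i)$ is nonzero only when $0\le X\le2$, and there $\tau(X)=0$. By Claim~\ref{clm: cube}, the right-hand side is at most $\eta I(\varphi)$. So \eqref{eq: pin} gives $2\,\val(\varphi,s)\ge1-0.005\lambda$.

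\medskip
The minimum cut has capacity at most $1/2$, and the cuts in Case 2 exceed it by at least $\lambda/200$. Multiplying all capacities by $200/\lambda$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem: switch}
For every $J\subseteq\set{1,\dots,n}$ there is a graph, called a \emph{switch}, that contains $U$ and two further vertices $p,p'$, called its \emph{ends}, with the following property. For every $i$ there is a number $\kappa_i\le801/\rho$ such that:
\begin{enumerate}
\item for any prescribed sides of $p$ and $p'$, the min-cut separating $S_i$ from $U\setminus S_i$ has capacity $\kappa_i+\one[i\in J]\cdot\one[p,p'\text{ are separated}]$; and
\item there is a flow of value $\kappa_i$ from $S_i$ to $U\setminus S_i$, called the \emph{control flow}. If $i\in J$, then the edges it does not use can carry one unit of flow between $p$ and $p'$.
\end{enumerate}
\end{lemma}
We say that the switch is \emph{on} for the indices in $J$.
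\begin{proof}
Let $z_i=-1$ for $i\in J$ and $z_i=1$ otherwise. Take four pins, disjoint except for $U$, for the vectors $(1,\dots,1)$, $z$, $(-1,\dots,-1)$ and $-z$. Add two centers. Join the first to $p$, $p'$ and the first two ports, and the second to $p$, $p'$ and the last two ports. These eight edges have capacity $1/2$.

Fix $i$, and let $\kappa_i$ be $1$ plus the sum of the min-cut values of the four pins. In a min-cut every port is on its prescribed side, because moving it there saves at least $1$ in its pin and costs at most $1/2$ outside.

If $i\in J$, then each center has one port on each side. It costs $1/2$ when $p,p'$ are together, and $1$ when they are separated. If $i\notin J$, then the first center costs $1/2$ for each end on side $-1$, and the second costs $1/2$ for each end on side $+1$. The total is then always $1$. This proves the first property.

For $i\notin J$, the second property follows from the max-flow min-cut theorem, with $p,p'$ treated as non-terminals. For $i\in J$, first delete the four edges at $p$ and $p'$. Each center still costs $1/2$, so the min-cut value remains $\kappa_i$. The deleted edges form two $p$--$p'$ paths of capacity $1/2$.
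\end{proof}

\subsection{A game that requires many states}\label{sec: game}

Identify $\Omega$ with $\set{0,1}^{2m}$. By the Gilbert--Varshamov bound, there is a systematic binary linear code $\enc:\Omega\to\set{0,1}^L$ with $L=O(m)$ and distance at least $L/10$. Let $\xset=\set{0,\dots,4}\times\set{1,\dots,L}$. A circuit of size $\poly(m)$ on $\xset$ accepts exactly the strings
\[\big(\enc(\pi_0\omega),\enc(\pi_1\omega),\dots,\enc(\pi_4\omega)\big),\qquad\omega\in\Omega.\]
Apply Theorem~\ref{thm: pcpp} to this circuit. For each $\omega$, fix an extension $(B_v(\omega))_{v\in\vset}$ of its string that satisfies all constraints. Let $\Sigma=\set{0,1}^Q$.

\paragraph{Questions and checks.}
The game has three phases.
\begin{enumerate}
\item A question $i$ of phase 1 is a constraint, or a single variable of $\xset$. Its honest answer $A_i(\omega)\in\Sigma$ lists the values $B_v(\omega)$ of its variables, padded with zeros.
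\item A question of phase 2 is an index $j\in\set{0,\dots,4}$.
\item A question of phase 3 is a variable $v\in\vset$. Its honest answer is $B_v(\omega)$.
\end{enumerate}
Each phase has at most $m^{C_0}$ questions, for a constant $C_0$. A \emph{check} is a tuple $(i,j,v,\chi)$ of three questions and a function $\chi:\Sigma\to\set{0,1}$, such that
\[\chi(A_i(\omega))=B_v(\pi_j\omega)\qquad\text{for all }\omega\in\Omega.\]

\paragraph{Strategies.}
A \emph{strategy} consists of finite probability spaces $(E_1,\mu_1)$ and $(E_2,\mu_2)$, together with:
\begin{itemize}
\item for each question $i$ of phase 1, a distribution on $\Sigma\times E_1$ with second marginal $\mu_1$;
\item for each question $j$ of phase 2, a distribution on $E_1\times E_2$ with marginals $\mu_1$ and $\mu_2$;
\item for each question $v$ of phase 3, a distribution on $E_2\times\set{0,1}$ with first marginal $\mu_2$.
\end{itemize}
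Three questions determine a Markov chain $(\alpha,e,e',\beta)$ whose consecutive pairs have these distributions. The \emph{error} of the strategy is the maximum of $\Pr[\chi(\alpha)\ne\beta]$ over all checks.

\begin{lemma}\label{lem: game}
Let $\delta=h/(40(Q+10))$. Every strategy with error at most $\delta$ has $|E_2|>|\Omega|/2$.
\end{lemma}
\begin{proof}
For $e'\in E_2$ and $v\in\vset$, let $R_{e'}(v)$ be a most likely value of $\beta$ given $e'$, under question $v$. Since $\alpha$ and $\beta$ are independent given $e'$, every check satisfies
\begin{equation}\label{eq: round}
\Pr[\chi(\alpha)\ne R_{e'}(v)]\le2\Pr[\chi(\alpha)\ne\beta]\le2\delta.
\end{equation}

We first decode the elements of $E_2$. Fix a constraint $i$. For $\alpha\in\Sigma$, let $\hat\alpha$ be $\alpha$ if it satisfies $i$, and a fixed satisfying assignment otherwise. For each variable $v$ of $i$, the function $\chi(\alpha)=\hat\alpha_v$ gives a check $(i,0,v,\chi)$. The joint distribution of $(\alpha,e')$ is the same in all these checks. So by \eqref{eq: round}, $R_{e'}$ violates $i$ with probability at most $2Q\delta$.

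Call $e'$ \emph{good} if $R_{e'}$ violates fewer than half of the constraints. By Markov's inequality, $e'\sim\mu_2$ is good with probability at least $1-4Q\delta$. For good $e'$, Theorem~\ref{thm: pcpp} gives a state $\omega(e')$ whose accepted string differs from $R_{e'}$ on at most $5L/200=L/40$ variables of $\xset$. Define $\omega(e')$ arbitrarily for the other $e'$. Let $\nu$ be the distribution of $\omega(e')$ for $e'\sim\mu_2$.

Next we show that $\nu$ is almost invariant. Fix $j\in\set{1,\dots,4}$. Draw $e\sim\mu_1$. Given $e$, independently draw $e'$ according to question $0$ of phase 2, and $e''$ according to question $j$. Both have distribution $\mu_2$. For $1\le\ell\le L$, let $i$ be the phase-1 question consisting of the variable $(j,\ell)$, and let $\chi$ return the first bit. Both $(i,0,(j,\ell),\chi)$ and $(i,j,(0,\ell),\chi)$ are checks. Using the same $\alpha$ in both, \eqref{eq: round} gives
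\[\Pr[R_{e'}(j,\ell)\ne R_{e''}(0,\ell)]\le4\delta.\]
So with probability at least $1-80\delta$, the strings $R_{e'}(j,\cdot)$ and $R_{e''}(0,\cdot)$ differ in fewer than $L/20$ positions. If moreover $e'$ and $e''$ are good, then $\enc(\pi_j\omega(e'))$ and $\enc(\omega(e''))$ differ in fewer than $L/40+L/20+L/40=L/10$ positions, so $\omega(e'')=\pi_j\omega(e')$. Hence the total variation distance between $\nu$ and its image $\pi_j\nu$ is at most $8Q\delta+80\delta=h/5$.

Finally, suppose that $|E_2|\le|\Omega|/2$. Then every level set $N_x=\set{\omega\mid\nu(\omega)>x}$ with $x\ge0$ has size at most $|\Omega|/2$. By Theorem~\ref{thm: expander},
\[\frac{4h}5\ge\sum_{j=1}^4d_{\mathrm{TV}}(\nu,\pi_j\nu)=\int_0^\infty\sum_{j=1}^4|N_x\setminus\pi_j(N_x)|\,dx\ge h\int_0^\infty|N_x|\,dx=h,\]
a contradiction.
\end{proof}

\subsection{Construction of the hard instance}\label{sec: instance}

Let $\rho,K,n$ be as in Section~\ref{sec: switch}, and assume that $m^{C_0}\le n$. Identify the questions of each phase with distinct indices in $\set{1,\dots,n}$. Let $U_1,U_2,U_3$ be disjoint copies of $U$. The terminal set is $T=T_1\cup T_2\cup T_3$, where
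\[T_1=U_1\cup\set{s_\alpha\mid\alpha\in\Sigma},\qquad T_2=U_2,\qquad T_3=U_3\cup\set{t_0,t_1}.\]
For each $\omega\in\Omega$, the graph $G$ has four vertices $\omega^1,\omega^2,\omega^3,\omega^4$, and two edges $(\omega^1,\omega^2)$ and $(\omega^3,\omega^4)$ of capacity $1/|\Omega|$. It also contains the following switches, with all capacities divided by $|\Omega|$:
\begin{enumerate}
\item for each $\omega$ and $\alpha\in\Sigma$, a switch with ends $s_\alpha,\omega^1$ that is on for the questions $i$ with $A_i(\omega)=\alpha$;
\item for each $\omega$ and $j\in\set{0,\dots,4}$, a switch with ends $\omega^2,(\pi_j\omega)^3$ that is on only for question $j$;
\item for each $\omega$ and $\beta\in\set{0,1}$, a switch with ends $\omega^4,t_\beta$ that is on for the questions $v$ with $B_v(\omega)=\beta$.
\end{enumerate}
The switches of phase $r$ use the copy $U_r$. Their vertices other than $U_r$ and the ends are private.

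For a question $i$ of phase $r$, add up the control flows for index $i$ in all switches of that phase. Let $D_{r,i}$ be the demand routed by this flow, which is supported on $U_r$. Let $W_{r,i}$ be its value, that is, the sum of $D_{r,i}$ over the copy of $S_i$. For any three questions $i,j,v$,
\[W_{1,i}+W_{2,j}+W_{3,v}\le W,\qquad\text{where}\quad W=801(2^Q+7)/\rho.\]

We will use only the following three properties of $G$.

\begin{claim}\label{clm: properties}
\leavevmode
\begin{enumerate}
\item[(a)] $\mc_G(T_1)\le1$ and $\mc_G(T_1\cup T_2)\le1$.
\item[(b)] For any three questions $i,j,v$, there is a demand $\sigma$ sending one unit in total from the terminals $s_\alpha$ to the terminals $t_\beta$, such that both demands $D_{1,i}+D_{2,j}+D_{3,v}\pm\sigma$ are feasible.
\item[(c)] For a check $(i,j,v,\chi)$, let $S$ consist of the copies of $S_i,S_j,S_v$ in $U_1,U_2,U_3$ respectively, the terminals $s_\alpha$ with $\chi(\alpha)=1$, and $t_1$. Then $\mc_G(S)\le W_{1,i}+W_{2,j}+W_{3,v}$.
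\end{enumerate}
\end{claim}
\begin{proof}
For (a), cut all edges $(\omega^1,\omega^2)$, or all edges $(\omega^3,\omega^4)$.

For (b), start with the control flows. For each $\omega$, send $1/|\Omega|$ units along
\[s_{A_i(\omega)}\to\omega^1\to\omega^2\to(\pi_j\omega)^3\to(\pi_j\omega)^4\to t_{B_v(\pi_j\omega)}.\]
These routes use only switches that are on. As $\pi_j$ is a permutation, no two of them share a switch or an edge. By Lemma~\ref{lem: switch}, they can be added to the control flows in either direction.

For (c), put $\omega^1,\omega^2$ on the side of $S$ iff $\chi(A_i(\omega))=1$, and put $\omega^3,\omega^4$ on that side iff $B_v(\omega)=1$. No edge outside the switches is cut. By the definition of a check, every switch that is on has both ends on the same side. Now apply Lemma~\ref{lem: switch} to each switch.
\end{proof}

\subsection{From a sparsifier to a strategy}

\begin{lemma}\label{lem: extract}
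If $G$ has a quality-$(1+\eps)$ cut sparsifier on $N$ vertices, then there is a strategy with $|E_2|\le N^2/4$ and error at most $\eps(W+12)$.
\end{lemma}
\begin{proof}
Let $H$ be the sparsifier, with parallel edges merged.

\paragraph{Step 1. The hidden states.}
Let $Y_1,Y_2\subseteq V(H)$ be min-cuts with $Y_1\cap T=T_1$ and $Y_2\cap T=T_1\cup T_2$. By submodularity, we may replace them with their intersection and union, so assume that $Y_1\subseteq Y_2$. Let $V_1=Y_1$, $V_2=Y_2\setminus Y_1$ and $V_3=V(H)\setminus Y_2$. Subdivide each edge between $V_1$ and $V_3$ by a new vertex, placed in $V_2$. This changes no terminal min-cut value.

For $r=1,2$, let $E_r$ be the set of edges between $V_r$ and $V_{r+1}$. Denote the endpoints of $e\in E_r$ by $e^-\in V_r$ and $e^+\in V_{r+1}$. Then $|E_r|\le N^2/4$. Claim~\ref{clm: properties}(a) gives $c(E_r)\le1+\eps$, and the flows in the next step show that $c(E_r)\ge1$. Set $\mu_r(e)=c(e)/c(E_r)$.

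\paragraph{Step 2. The distribution for one question.}
Fix a question $i$ of phase $r$, and choose questions for the other two phases arbitrarily. By Observation~\ref{obs: feasible}, $H$ has flows $F^+$ and $F^-$ that route the two demands of Claim~\ref{clm: properties}(b). Let
\[F=(F^++F^-)/2,\qquad Z=(F^+-F^-)/2.\]
On every edge,
\begin{equation}\label{eq: split}
|F(e)|+|Z(e)|=\max\set{|F^+(e)|,|F^-(e)|}\le c(e).
\end{equation}
On $V_r$, the net outflow of $F$ is $D_{r,i}$. The flow $Z$ routes $\sigma$. After discarding cycles, it decomposes into paths from the terminals $s_\alpha$ to the terminals $t_\beta$, with total weight $1$ and with load at most $|Z(e)|$ on each edge $e$.

Every path crosses $E_1$ an odd number of times, and $c(E_1)\le1+\eps$. Hence the paths that cross $E_1$ more than once have weight at most $\eps/2$, and by \eqref{eq: split}, $\sum_{e\in E_1}|F(e)|\le\eps$. The same holds for $E_2$. Keep only the paths that cross each of $E_1,E_2$ exactly once. They have weight at least $1-\eps$, and each has the form
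\[s_\alpha\leadsto e^-\to e^+\leadsto e'^-\to e'^+\leadsto t_\beta,\qquad e\in E_1,\ e'\in E_2,\]
with its three segments inside $V_1$, $V_2$ and $V_3$.

From each kept path, record $(\alpha,e)$ if $r=1$, $(e,e')$ if $r=2$, and $(e',\beta)$ if $r=3$. Give the record the weight of the path divided by $1+\eps$. The resulting measure has mass at least $1-2\eps$, and each of its marginals on $E_1$ or $E_2$ is at most $\mu_1$ or $\mu_2$ pointwise. We add mass at most $2\eps$ to make these marginals exactly $\mu_1$ and $\mu_2$. For $r=2$ the two deficits have equal mass, and we add any coupling of them. This is the distribution that the strategy uses for question $i$.

Each record names two vertices of $V_r$, which we call its \emph{ends}: $s_\alpha,e^-$ for $r=1$, then $e^+,e'^-$ for $r=2$, and $e'^+,t_\beta$ for $r=3$.

\paragraph{Step 3. An inequality for one phase.}
Let $y:V(H)\to\set{0,1}$ be any cut whose restriction to $U_r$ is the indicator of $S_i$. Let $c_r(y)$ be the capacity of the edges inside $V_r$ that it cuts. By \eqref{eq: split},
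\[c_r(y)\ge\sum_{(u,w)\in E(H[V_r])}F(u,w)\,(y_u-y_w)+\sum_{(u,w)\in E(H[V_r])}|Z(u,w)|\cdot|y_u-y_w|,\]
where $F(u,w)$ is the net flow from $u$ to $w$.

The first sum is the net outflow of $F$ from $\set{u\in V_r\mid y_u=1}$ along edges inside $V_r$. The net outflow along all edges is $W_{r,i}$, and the edges of $E_1\cup E_2$ carry at most $2\eps$. So the first sum is at least $W_{r,i}-2\eps$. The second sum is at least the weight of the kept paths whose $r$-th segment has its ends separated by $y$. Accounting for the added mass, a random record for question $i$ satisfies
\begin{equation}\label{eq: local}
\Pr[\,y\text{ separates the ends of the record}\,]\le c_r(y)-W_{r,i}+4\eps.
\end{equation}
This holds whatever $y$ does on the other terminals. In particular, it does not matter which questions were chosen for the other phases in Step 2.

\paragraph{Step 4. Bounding the error.}
Consider a check $(i,j,v,\chi)$ and its Markov chain $(\alpha,e,e',\beta)$. Let $y$ be a min-cut in $H$ for the set $S$ of Claim~\ref{clm: properties}(c), so that $y(s_\alpha)=\chi(\alpha)$ and $y(t_\beta)=\beta$. If $\chi(\alpha)\ne\beta$, then $y$ separates two consecutive vertices of the sequence
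\[s_\alpha,\ e^-,\ e^+,\ e'^-,\ e'^+,\ t_\beta.\]
Three of these five events are bounded by \eqref{eq: local}. Since $c(E_r)\ge1$, the other two have probability at most the capacity that $y$ cuts in $E_1$ and in $E_2$, respectively. The five edge sets involved partition $E(H)$. Therefore
\[\Pr[\chi(\alpha)\ne\beta]\le\mc_H(S)-(W_{1,i}+W_{2,j}+W_{3,v})+12\eps\le\eps W+12\eps,\]
where the last step uses $\mc_H(S)\le(1+\eps)\mc_G(S)$ and Claim~\ref{clm: properties}(c).
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm: main}}

Let $\delta$ be the constant of Lemma~\ref{lem: game}, and set
\[C_1=\max\set{10^7,\ 1602(2^Q+7)/\delta},\qquad\rho=C_1\eps,\qquad K=\lfloor k/4\rfloor.\]
Note that $k\ge4/\eps_0^2$. For a small enough constant $\eps_0$, we thus have $\rho\le10^{-6}$, $12\eps\le\delta/2$, $K\ge k/8$ and $3K+2^Q+2\le k$. Also $\rho^2K\ge10^{12}\eps^2k\ge10^{12}$. So Section~\ref{sec: switch} applies, and \eqref{eq: n} gives
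\[n\ge(\eps^2k)^{c'/\eps^2},\qquad\text{where }c'=10^{-6}/C_1^2.\]
Let $m=\lfloor n^{1/C_0}\rfloor$. As $\eps^2k\ge4$, a small enough $\eps_0$ also ensures that $m\ge\max\set{2,n^{1/(2C_0)}}$.

Let $G$ be the graph of Section~\ref{sec: instance}, with isolated terminals added to $T_1$ so that $|T|=k$. Suppose that $G$ has a quality-$(1+\eps)$ cut sparsifier on $N$ vertices. By the choice of $C_1$, $\eps W\le\delta/2$. So Lemma~\ref{lem: extract} gives a strategy with error at most $\delta$. By Lemma~\ref{lem: game}, $N^2/4>4^m/2$, and hence
\[N>2^m\ge2^{(\eps^2k)^{c/\eps^2}},\qquad\text{where }c=c'/(2C_0).\]
This proves Theorem~\ref{thm: main}.

\section{Proof of Theorem~\ref{thm: contraction}}\label{sec: contraction}

Here the hard instance is a single cube graph $G$ from Section~\ref{sec: cube}, with $T=U$ and $K=k$. Set
\[\eta=\zeta=\frac1{12q},\qquad\theta=\frac1\eta,\qquad\psi_j(x)=\psi(x)=\tanh(x/\eta),\qquad d=\Big\lfloor\frac{\ln k}{2\ln(24q)}\Big\rfloor-1\ge\frac{\ln k}{6\ln(24q)}.\]
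Then $(1-\rho^2)^{-d}=(1+\theta^2)^d\le(4/\eta^2)^d\le\eta^2k/4$. So Lemma~\ref{lem: sampling} gives $n\ge\frac14k^{\Omega(1/(q^2\log q))}$ and $\E|f_i-\Lambda(X_i)|\le\eta$ for all $i$. We compare the min-cuts of the sets $S_i$ before and after contraction.

\begin{claim}\label{clm: before}
For every $i$, $2\cdot\mc_G(S_i)\le5\eta$.
\end{claim}
\begin{proof}
Take $\varphi(b)=b_i$. Then $I(\varphi)=\E[\psi'(X_i)]\le2\gamma(0)<1$. Since $\Lambda$ and $\psi$ have the same sign and $\gamma\le0.4$,
\[1-\E[\Lambda(X_i)\psi(X_i)]\le0.4\int_{\R}\big((1-|\Lambda|)+(1-|\psi|)\big)=0.4\,\big(4\gamma(0)+2\ln2\big)\,\eta\le2\eta.\]
By Claim~\ref{clm: cube}, twice the capacity of this cut is at most $2\eta+\eta+2\eta$.
\end{proof}

\begin{claim}\label{clm: after}
Let $H$ be obtained by contracting $G$ to $N$ vertices, where $\ln N\le\eta^2n/32$. Then $2\cdot\mc_H(S_i)\ge1/2-\eta$ for some $i$.
\end{claim}
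\begin{proof}
Let $\Pi$ be the part that contains the random vertex $b$. The coordinates of $b$ are independent given $a$, so the mutual informations, in nats, satisfy $\sum_i\mathrm I(b_i;\Pi\mid a)\le\ln N$. Fix $i$ with $\mathrm I(b_i;\Pi\mid a)\le\eta^2/32$.

A cut in $H$ separating $S_i$ from $U\setminus S_i$ is a cut $\varphi$ in $G$ for which $\varphi(b)$ is a function of $\Pi$. We have $\psi'=(1-\psi^2)/\eta$ and $(1-\psi(X_i)^2)\,\Delta_i=\E[\varphi(b)(b_i-\psi(X_i))\mid a]$. By Pinsker's and Jensen's inequalities,
\[\E\big[\psi'(X_i)\,|\Delta_i|\big]\le\frac1\eta\,\E\,\big|\E[b_i\mid\Pi,a]-\psi(X_i)\big|\le\frac1\eta\sqrt{2\,\mathrm I(b_i;\Pi\mid a)}\le\frac14.\]

Define $\tau$ by $\tau(x)\gamma(x)=\int_x^\infty\Lambda\gamma$. As $\Lambda$ is odd and lies in $[0,1]$ on $[0,\infty)$, the function $\tau$ is even and satisfies $0\le\tau(x)\le\Phi(-|x|)/\gamma(x)\le2$. Integrating by parts and applying Claim~\ref{clm: cube},
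\[\E[\Lambda(X_i)\bar\varphi]=\E[\tau(X_i)\,\partial_i\bar\varphi]\le\tfrac12+2\eta I(\varphi).\]
So twice the capacity of the cut is $1-\E[f_i\bar\varphi]+2\eta I(\varphi)\ge1/2-\eta$.
\end{proof}

Since $1/2-\eta\ge11/24>5\eta q$, Claims~\ref{clm: before} and~\ref{clm: after} show that every quality-$q$ contraction-based cut sparsifier of $G$ has more than $\exp(\eta^2n/32)$ vertices. This proves Theorem~\ref{thm: contraction}.

\appendix
\section{Missing Proofs}\label{apd}

\subsection{Proof of Lemma~\ref{lem: sampling}}

Let $n'=\lfloor e^{\eta^2d/4}\rfloor$, and draw $g_1,\dots,g_{n'}$ independently and uniformly from $\{\pm1/\sqrt d\}^d$. By Hoeffding's inequality, a given pair has $|\langle g_i,g_j\rangle|>\eta$ with probability at most $2e^{-\eta^2d/2}$. By a union bound, some outcome has no such pair. Fix this outcome.

Let $r(\xi,a)$ be the density of a pair of $\rho$-correlated standard Gaussian vectors in $\R^d$ with respect to an independent pair. For independent standard Gaussians $\xi$ and $a$,
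\[\E_a[r(\xi,a)]=1,\qquad\E_\xi\big[\mathrm{sign}\langle\xi,g_i\rangle\cdot r(\xi,a)\big]=\Lambda(\langle a,g_i\rangle),\qquad\E_{\xi,a}[r(\xi,a)^2]=(1-\rho^2)^{-d}.\]
The second identity holds because, in the correlated pair, $\langle\xi,g_i\rangle$ given $a$ is normal with mean $\rho\langle a,g_i\rangle$ and variance $1-\rho^2$. The third follows from the Hermite expansion of $r$, in which each of the $d$ coordinates contributes a factor $\sum_{\ell\ge0}\rho^{2\ell}$.

Draw independent standard Gaussians $\xi_t$ for $t\in U$. Set $r_t=r(\xi_t,\cdot)$ and $S_i=\set{t\mid\langle\xi_t,g_i\rangle>0}$. For fixed $a$, the value $f_i(a)$ is an average of $K$ independent random variables with mean $\Lambda(\langle a,g_i\rangle)$. Hence
\[\E_{\xi}\,\E_a\big|f_i(a)-\Lambda(\langle a,g_i\rangle)\big|\le\sqrt{(1-\rho^2)^{-d}/K}.\]
Fix vectors $\xi_t$ for which the average of the inner expectation over $i$ obeys this bound. By Markov's inequality, at least half of the indices have error at most twice the bound. We keep these indices, of which there are at least $n'/2\ge\frac14e^{\eta^2d/4}$.

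\end{document}
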